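# Exact Gaussian Performance from Fast Measurement Operators for General Low Dimensional Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp results on recovery from linear measurements are nearly always proved for Gaussian matrices, which are expensive to store and to apply. Guarantees for fast operators on general models lose logarithmic or constant factors. We show that this loss can be avoided by a cascade of eight Fourier-type transforms and random signed permutations. Consider any optimization problem with a bounded number of vector variables, ranging over arbitrary bounded sets and minimized or maximized in any order, whose objective is Lipschitz in the variables and their measurements. We prove that its value under the fast operator equals its Gaussian value to leading order, with Gaussian tails. No convexity, separability or incoherence is assumed. The transform length need only be a large constant multiple of the number of measurements and of the squared Gaussian mean widths. Zero padding always achieves this in time $O(n\log n)$. It follows that Gordon's theorem, the phase transitions of convex recovery, and the guarantees of generalized CoSaMP hold for the fast operator with their Gaussian constants.

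**Index Terms.** Compressive sampling, fast transforms, Gaussian mean width, union of subspaces, universality.

## I. Introduction

Sparse vectors, low-rank matrices and general unions of subspaces share one recovery theory, governed by the Gaussian mean width. Starting from Gordon's theorem [2], this theory gives explicit measurement counts [3], exact phase transitions [4] and exact estimation errors [5]. Tirer and Giryes [1] used it to analyze generalized CoSaMP (GCoSaMP) on an arbitrary union of subspaces.

These results concern measurements
$$y=Ax+e,\qquad A\in\mathbb R^{m\times n},\quad m\le n,$$
where $A$ has independent standard normal entries. One product with such a matrix takes order $mn$ operations, so large problems use fast transforms instead. The imaging experiments of [1] use Fourier measurements, and that paper leaves non-Gaussian matrices as an open direction. Experiments indicate that fast operators often have the same thresholds as Gaussian matrices [6], [7]. We ask whether one fast operator can provably reproduce Gaussian performance, including the constants, for all models.

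One line of work treats fast operators on general sets, but not sharply. Restricted isometry estimates [8]–[10] yield embeddings of finite sets [11] and of arbitrary sets [12], with extra logarithmic factors in $m$. The optimal order of $m$ is attained in [13], [14] when the sparsity, or the logarithm of the number of points, is at most about $\sqrt n$; see also [15]. Particular Gaussian features have been established for double circulant matrices [16] and for low-order moments of Kac's walk [17].

A second line of work is sharp, but restricts the matrix or the problem. Oymak and Tropp [18] and Han and Shen [19] prove universality for matrices with independent entries. For structured matrices, universality is known for message passing iterations [20] and for regression with separable convex penalties [21], with $m$ proportional to $n$. These results do not cover global optima over nonconvex models, on which the guarantees of greedy methods depend.

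**Contribution.** Let $\Phi$ be the operator of Section III, built from eight transforms of length $N\ge n$, and let $G$ be Gaussian. For problems of the form
$$\operatorname{val}(A)=\inf_{x_1\in X_1}\sup_{x_2\in X_2}\cdots\;L(x_1,Ax_1,\dots,x_k,Ax_k),$$
with any order of infima and suprema, we show that with high probability
$$\operatorname{val}(\Phi)=\mathbb E\operatorname{val}(G)+o(\sqrt d),\qquad d=\max\{m,w(X_1)^2,\dots,w(X_k)^2\},$$
as $d\to\infty$ and $N/d\to\infty$. The comparison is two-sided, and it applies even when the Gaussian value is unknown. Its error is measured against the intrinsic dimension $d$, so it remains sharp when $m\ll n$.

Section II collects the tools. Section III defines the operator, proves the main theorem and applies it to GCoSaMP. Section IV gives further applications, and Section V concludes. The lemmas are proved in the appendices.

## II. Notations and Preliminaries

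The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm, and $\mathbb B^n,\mathbb S^{n-1}$ are the unit ball and sphere. For a random variable, $\|Z\|_{L_t}=(\mathbb E|Z|^t)^{1/t}$. Constants $C$ are absolute, constants $C_k$ depend only on $k$, and both may change between lines. The matrix $G$ has independent standard normal entries. We put $b_m=\mathbb E\|g\|\ge\sqrt m-1$, where $g\sim\mathcal N(0,I_m)$.

For $v\in\mathbb R^N$, let $\|v\|_{(s)}$ be the Euclidean norm of its $s$ largest entries in magnitude. Let $\kappa_V(s)$ be the largest norm of an $s\times s$ submatrix of $V$, and set $\ell(s)=s\log(eN/s)$. *Clipping* $v$ at level $\tau$ means writing $v=\bar v+\tilde v$ with $\bar v_i=\max\{-\tau,\min\{\tau,v_i\}\}$. Both parts are 1-Lipschitz functions of $v$.

A *random signed permutation* acts by $(Rv)_i=\epsilon_iv_{\pi(i)}$, where the signs $\epsilon_i$ and the permutation $\pi$ are uniform and independent.

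**Definition 1.** The Gaussian mean width of $X\subset\mathbb R^n$ is $w(X)=\mathbb E\sup_{x\in X}\langle g,x\rangle$, where $g\sim\mathcal N(0,I_n)$.

**Definition 2.** A *problem of order $k$ and scale $d\ge m$* consists of:

- nonempty sets $X_1,\dots,X_k\subset\mathbb B^n$ with $w(X_j)\le\sqrt d$;
- arbitrary functions $f_j:X_j\to[-1,1]$;
- a choice $\operatorname{opt}_j\in\{\inf,\sup\}$ for each $j$;
- a real function $L$ of $k$ triples $(x_j,t_j,v_j)\in\mathbb B^n\times[-1,1]\times\mathbb R^m$ such that
$$|L(x,t,v)-L(x',t',v')|\le\max_j\|v_j-v_j'\|+\sqrt d\,\max_j\big(\|x_j-x_j'\|+|t_j-t_j'|\big).\tag{1}$$

Its value at $A\in\mathbb R^{m\times n}$ is
$$\operatorname{val}(A)=\underset{x_1\in X_1}{\operatorname{opt}_1}\cdots\underset{x_k\in X_k}{\operatorname{opt}_k}\;L\big((x_j,f_j(x_j),Ax_j)_{j\le k}\big).$$

The functions $f_j$ allow penalties that are not Lipschitz. The value is 1-Lipschitz in $A$ for the spectral norm, hence also for the Frobenius norm.

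We use the following standard facts.

**(F1)** For $t\ge1$, $\|\sum_i\epsilon_ic_i\|_{L_t}\le\sqrt t\,\|c\|$. For any $Z$ and $a>0$, $\mathbb P(|Z|>e^a\|Z\|_{L_t})\le e^{-at}$.

**(F2)** A 1-Lipschitz function $f$ of a standard Gaussian vector satisfies $\mathbb Ee^{\lambda(f-\mathbb Ef)}\le e^{\lambda^2/2}$ and $\operatorname{Var}f\le1$ [22].

**(F3)** For fixed index sets $S,T$ and $\lambda\ge0$, we have $\mathbb Ee^{\lambda|S\cap\pi^{-1}T|}\le\exp(e^\lambda|S||T|/N)$ [23]. If a transposition changes $f(\pi)$ by at most $a$, then for $t\ge1$ we have $|f-\mathbb Ef|\le Ca\sqrt{Nt}$ with probability at least $1-e^{-t}$ [22].

**(F4)** (Talagrand [24].) Every bounded $X$ has partitions $\mathcal A_i$, $i\ge0$, with $|\mathcal A_i|\le2^{2^i}$ and
$$\sup_{x\in X}\sum_i2^{i/2}\operatorname{diam}\mathcal A_i(x)\le Cw(X),$$
where $\mathcal A_i(x)$ is the part containing $x$. Moreover, suppose that a random vector $\xi$ satisfies $\|\langle\xi,x\rangle\|_{L_t}\le\sqrt t\,\|x\|$ for all $x$ and $t\ge1$. If $0\in T\subset r\mathbb B^n$ and $t\ge 1$, then $\sup_{x\in T}|\langle\xi,x\rangle|\le C(w(T)+r\sqrt t)$ with probability at least $1-e^{-t}$.

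**(F5)** (Gordon [2].) For $X\subset\mathbb S^{n-1}$ and $G$ of size $m\times n$,
$$\mathbb E\inf_X\|Gx\|\ge b_m-w(X),\qquad \mathbb E\sup_X\|Gx\|\le b_m+w(X),$$
$$\mathbb E\min_{\|\theta\|=1}\sup_X\langle\theta,Gx\rangle\ge w(X)-b_m.$$

## III. Operator and Recovery Guarantees

Fix $N\ge n$ and an orthogonal $N\times N$ matrix $F$ with $|F_{ij}|\le2/\sqrt N$. The Walsh–Hadamard, discrete cosine and Hartley transforms qualify. Let $R_*,R_0,\dots,R_4$ be independent random signed permutations, and define
$$V=FR_*F,\qquad \Phi=\sqrt N\,\big[R_0VR_1VR_2VR_3VR_4\big]_{m\times n},\tag{2}$$
where the brackets select the upper left $m\times n$ block. Thus $\Phi$ pads its input with zeros, applies the cascade, and keeps $m$ entries. For the transforms just listed, products with $\Phi$ and $\Phi^T$ take $O(N\log N)$ operations. Shorter cascades of this kind are used in randomized linear algebra [25].

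**Theorem 1.** *There is a function $K(k,\varepsilon)$ such that, with probability at least $1-1/N$ over $R_*$, the following holds. Let $\varepsilon\in(0,1)$, and fix any problem of order at most $k$ and scale $d$ with $N\ge K(k,\varepsilon)\,d$. Then for $0\le u\le\sqrt d$,*
$$\mathbb P\Big(\big|\operatorname{val}(\Phi)-\mathbb E\operatorname{val}(G)\big|>\varepsilon\sqrt d+u\Big)\le3e^{-u^2/2},\tag{3}$$
*where the probability is over $R_0,\dots,R_4$.*

*Proof.* The argument rests on four lemmas. The first identifies the good event for $R_*$.

**Lemma 2.** *With probability at least $1-1/N$, we have $\kappa_V(s)\le C(s/N)^{0.3}$ for all $1\le s\le N$.*

From now on $V$ is fixed with this property. Put $U=R'VRVR''$, with independent random signed permutations. The cascade in (2) has the law of $U_1U_2$, where $U_1,U_2$ are independent copies of $U$. Since $\kappa_{V^T}=\kappa_V$, the next two lemmas also hold for $V^T$ and $U^T$.

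**Lemma 3.** *Let $x,y\in\mathbb B^N$ and $a,b\in\mathbb R^N$ be fixed.*

*(a) For integers $1\le s\le N$, $\big\|\,\|VRx\|_{(s)}\big\|_{L_s}\le C(s/N)^{0.28}$.*

*(b) For integers $1\le t\le N/2$, $\|\langle a,Rb\rangle\|_{L_t}\le3\|a\|_{(t)}\|b\|_{(t)}+\sqrt{2t/N}\,\|a\|\|b\|$.*

*(c) For $t\ge1$, $\|\langle y,Ux\rangle\|_{L_t}\le C\sqrt{t/N}$.*

The next lemma treats problems with finitely many choices.

**Lemma 4.** *For $k\ge1$ and $\delta\in(0,1)$ there is $c(k,\delta)>0$ with the following property. Let $m\le h\le c(k,\delta)N$ be positive integers, and let $\Omega=\Omega_1\times\dots\times\Omega_k$ have at most $e^h$ elements. For $\omega\in\Omega$, let $x_{\omega1},\dots,x_{\omega k}\in\mathbb B^N$, and let $L_\omega:(\mathbb R^m)^k\to\mathbb R$ be 1-Lipschitz for the norm $\max_j\|v_j\|$. Set*
$$\nu(A)=\underset{\omega_1}{\operatorname{opt}_1}\cdots\underset{\omega_k}{\operatorname{opt}_k}\;L_\omega(Ax_{\omega1},\dots,Ax_{\omega k}).$$
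*If $A$ consists of any $m$ prescribed rows of $\sqrt N\,U$, then for $0\le u\le\sqrt h$,*
$$\mathbb P\big(|\nu(A)-\mathbb E\nu(G)|>\delta\sqrt h+u\big)\le2e^{-u^2/2}+e^{-h}.\tag{4}$$

Replacing $X_j$ by a net does not suffice, because a set of tiny diameter can carry most of the width of $X_j$. The last lemma shows that both matrices map such a set approximately onto a ball of the same radius.

**Lemma 5.** *For $\delta\in(0,1/2)$ there is $c'(\delta)>0$ with the following property. Let $(m+1)\log(3/\delta)\le h\le c'(\delta)N$. Let $p\in Z\subset\mathbb R^n$, where $w(Z)\le\sqrt d$ and $\sqrt h\operatorname{diam}Z\le\delta\sqrt d$. For each $A\in\{\Phi,G\}$, with probability at least $1-Ce^{-2h}$, the Hausdorff distance between $AZ$ and $Ap+w(Z)\mathbb B^m$ is at most $C\sqrt{\delta d}$.*

Lemmas 2–5 are proved in Appendices A–D. We now combine them. Let $\delta$ be small in terms of $k$ and $\varepsilon$, and then let $K$ be large in terms of $k$ and $\delta$.

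*Step 1: cells.* Apply (F4) to $X_j$. Consider $\lceil C/\delta\rceil$ consecutive indices $i$, starting at the first one with $2^i\ge d/\delta$. For each $x\in X_j$, at least one of them satisfies
$$2^{i/2}\operatorname{diam}\mathcal A_i(x)\le\delta\sqrt d.$$
Split each part selected in this way into at most $3/\delta$ nonempty pieces, on each of which $f_j$ varies by at most $\delta$. Call these pieces *cells of level $h=2^i$*.

The cells cover $X_j$ and have diameter at most $\delta$. Their levels lie between $d/\delta$ and $h_1=2^{C/\delta}d$. Over all $j$, the number of cells of level $h$ is at most $3k2^h/\delta\le e^h$. Choose a point $p_Z$ in each cell $Z$.

*Step 2: a finite problem.* Let $A\in\{\Phi,G\}$. By a union bound over cells and levels, the conclusion of Lemma 5 holds for all cells outside an event of probability $Ce^{-d/\delta}$.

Let $\Omega_j$ be the set of pairs $(Z,z)$, where $Z$ is a cell of $X_j$ and $z$ belongs to a fixed $\delta$-net of $\mathbb B^m$ of size at most $(3/\delta)^m$. Define $\nu(A)$ by optimizing over $\Omega_j$ instead of $X_j$, with the triple $(x,f_j(x),Ax)$ replaced by
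$$\big(p_Z,\;f_j(p_Z),\;Ap_Z+w(Z)z\big).$$
Outside the exceptional event, each triple of either kind is close to one of the other kind. The three components differ by at most $\delta$, $\delta$ and $C\sqrt{\delta d}$, respectively. Replacing one variable at a time and using (1), we obtain
$$|\operatorname{val}(A)-\nu(A)|\le Ck\sqrt{\delta d}.\tag{5}$$

The difference $Y=\operatorname{val}(G)-\nu(G)$ is 2-Lipschitz, so its variance is at most 4. The exceptional event $E$ has probability at most $\delta$. Hence
$$|\mathbb E[(Y-\mathbb EY)1_{E^c}]|=|\mathbb E[(Y-\mathbb EY)1_E]|\le2\sqrt\delta.$$
Together with (5) and $d\ge1$, this gives
$$|\mathbb E\operatorname{val}(G)-\mathbb E\nu(G)|\le Ck\sqrt{\delta d}.\tag{6}$$

*Step 3: comparison.* We have $|\Omega|\le e^{h_2}$ for $h_2=\lceil3kh_1\rceil$, and $h_2/d$ is bounded in terms of $k$ and $\delta$. Condition on $U_2$, and apply Lemma 4 to $U_1$ and the vectors $U_2p_Z$. By rotation invariance, the Gaussian expectation is still $\mathbb E\nu(G)$. With a sufficiently small accuracy parameter in that lemma, we get
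$$|\nu(\Phi)-\mathbb E\nu(G)|\le\delta\sqrt d+u$$
outside an event of probability $2e^{-u^2/2}+e^{-h_2}$.

Add (5) and (6). For small $\delta$, the total error is at most $\varepsilon\sqrt d+u$. The additional failure probability satisfies $e^{-h_2}+Ce^{-d/\delta}\le e^{-d}\le e^{-u^2/2}$. This proves (3). ∎

All probabilities below are conditional on a good $R_*$. Applying the theorem to $\inf\|Ax\|$ and $\sup\|Ax\|$, and using (F5), gives Gordon's theorem with its sharp constant.

**Corollary 6.** *Let $X\subset\mathbb S^{n-1}$, $d\ge\max\{m,w(X)^2\}$, $N\ge K(1,\varepsilon)d$ and $0\le u\le\sqrt d$. With probability at least $1-6e^{-u^2/2}$,*
$$\sup_{x\in X}\big|\|\Phi x\|-b_m\big|\le w(X)+u+\varepsilon\sqrt d.$$

We next apply this to GCoSaMP [1]. Let $\mathcal S$ be a family of subspaces, $\mathcal S^B$ the family of sums of $B$ of its members, and $\mathcal U^B$ the union of those sums. The algorithm starts from $x^0=0$ and $\mathcal V^0=\{0\}$, and repeats three steps:

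1. Choose $\mathcal W\in\mathcal S^2$ closest to $A^T(y-Ax^{t-1})$.
2. Let $\tilde x$ minimize $\|y-Az\|$ over $z\in\mathcal V^{t-1}+\mathcal W$.
3. Choose $\mathcal V^t\in\mathcal S$ closest to $\tilde x$, and let $x^t$ be the projection of $\tilde x$ onto it.

As in [1], the closest subspaces are assumed to exist.

**Corollary 7.** *Let $N\ge K(1,\varepsilon)m$ and $u\ge0$, and fix the noise $e$. Put*
$$\sqrt{m_0}=w(\mathcal U^4\cap\mathbb S^{n-1})+u+\varepsilon\sqrt m,\qquad r=1-\Big(\frac{b_m-\sqrt{m_0}}{b_m+\sqrt{m_0}}\Big)^2.$$
*If $b_m\ge14.5\sqrt{m_0}$, then $\rho=4r/\sqrt{1-r^2}<1$. Moreover, with probability at least $1-9e^{-u^2/2}$, for all $x\in\mathcal U^1$ and all $t$, the iterates for $y=\Phi x+e$ satisfy*
$$\|x^t-x\|\le\rho^t\|x\|+\frac1{1-\rho}\Big(\frac4{\sqrt{1-r^2}}+\frac2{1-r}\Big)\frac{\sqrt{m_0}}{(b_m+\sqrt{m_0})^2}\,\|e\|.$$

*Proof.* Appendices A–C of [1] establish the following deterministic implication. Suppose that $0<\alpha\le\|Az\|\le\beta$ and $\langle e,Az\rangle\le\gamma\|e\|$ for all $z\in\mathcal U^4\cap\mathbb S^{n-1}$. Then, with $r=1-\alpha^2/\beta^2$,
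$$\|x^t-x\|\le\frac{4r}{\sqrt{1-r^2}}\|x^{t-1}-x\|+\Big(\frac4{\sqrt{1-r^2}}+\frac2{1-r}\Big)\frac\gamma{\beta^2}\|e\|.$$
Corollary 6 with $d=m$ gives $\alpha=b_m-\sqrt{m_0}$ and $\beta=b_m+\sqrt{m_0}$. For $e\ne0$, Theorem 1 applied to $\sup_z\langle e/\|e\|,Az\rangle$ gives $\gamma=\sqrt{m_0}$. Finally, $r\le1-(13.5/15.5)^2<17^{-1/2}$, so $\rho<1$. Iterating proves the claim. ∎

**Discussion.** Corollary 7 has the threshold, contraction factor and noise coefficient of [1]. The only change in these quantities is the term $\varepsilon\sqrt m$.

When $d=o(n)$, we may take $N=n$, and $\varepsilon$ tends to zero without any padding. In general, every subset of $\mathbb B^n$ has squared width at most $n$. A single operator with $N\ge K(k,\varepsilon)n$ therefore serves all sets, at cost $O_{k,\varepsilon}(n\log n)$.

Some condition on $N/d$ is necessary. If $N=n$, then $\|\Phi\|=\sqrt n$, whereas $\|G\|\approx\sqrt n+\sqrt m$.

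Theorem 1 is false for matrices of independent signs. For $X=\{e_1\}$ and $L=\|v\|_1/\sqrt m$, such a matrix has value $\sqrt m$, while the Gaussian mean is $\sqrt{2m/\pi}$. The cascade has no such exceptional sets.

## IV. Examples

### A. Convex Recovery

Minimizing a convex function subject to $Az=Ax$ recovers $x$ uniquely if and only if $\ker A$ meets the descent cone at $x$ only in zero [3]. Both sides of the Gaussian phase transition hold for $\Phi$.

**Corollary 8.** *Let $\mathcal C\subset\mathbb R^n$ be a nonzero convex cone containing $0$. Put $\omega=w(\mathcal C\cap\mathbb S^{n-1})$ and $d=\max\{m,\omega^2\}$. Let $N\ge K(2,\varepsilon)d$, $0\le u\le\sqrt d$ and $\Delta=\varepsilon\sqrt d+u+1$. Each of the following holds with probability at least $1-3e^{-u^2/2}$.*

*(a) If $\sqrt m>\omega+\Delta$, then $\mathcal C\cap\ker\Phi=\{0\}$.*

*(b) If $\sqrt m<\omega-\Delta$, then $\mathcal C\cap\ker\Phi\ne\{0\}$.*

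*Proof.* Part (a) follows from (3) and (F5), applied to $\inf\|Ax\|$ over $\mathcal C\cap\mathbb S^{n-1}$.

For (b), let $X$ be the convex hull of $\mathcal C\cap\mathbb S^{n-1}$. Regard $\mathbb B^m$ as a subset of $\mathbb B^n$, and consider
$$\operatorname{val}(A)=\sup_{z\in\mathbb B^m}\inf_{x\in X}\|Ax-\omega z\|=\big(\omega-\mu(A)\big)_+,\qquad\mu(A)=\min_{\|\theta\|=1}\sup_{x\in X}\langle\theta,Ax\rangle.$$
The equality is the dual formula for the distance to a convex set. By (F2) and (F5), $\mathbb E\operatorname{val}(G)\le\sqrt m+1$. Theorem 1 then gives $\operatorname{val}(\Phi)<\omega$, that is, $\mu(\Phi)>0$.

Thus the convex cone $\Phi\mathcal C$ lies in no half-space, so it equals $\mathbb R^m$. If $\mathcal C$ is a subspace, then $\dim\mathcal C\ge\omega^2>m$ and we are done. Otherwise, choose $x\in\mathcal C$ with $-x\notin\mathcal C$, and choose $x'\in\mathcal C$ with $\Phi x'=-\Phi x$. Then $x+x'$ is a nonzero element of $\mathcal C\cap\ker\Phi$. ∎

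The transition therefore occurs at $m\approx\omega^2$, as in [4]. This covers $\ell_1$ minimization at linear or sublinear sparsity, nuclear norm minimization, and analysis $\ell_1$ minimization with any analysis operator.

### B. Sparse, Low-Rank and Combined Models

Let $X$ be the set of unit vectors in a model. These may be sparse vectors, low-rank matrices or tensors, vectors sparse in a coherent dictionary, or sums of synthesis and analysis components. Suppose that $w(X)^2=O(m)$, $m\to\infty$ and $N/m\to\infty$. By (3), the restricted singular values
$$\inf_X\|\Phi x\|/\sqrt m\qquad\text{and}\qquad\sup_X\|\Phi x\|/\sqrt m$$
differ from their Gaussian means by $o(1)$ in probability.

This is stronger than Corollary 6, because Gordon's bounds need not be tight on nonconvex sets. Any better estimate of Gaussian restricted isometry constants holds for $\Phi$ as well.

### C. Estimation Error

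Let $X\subset\mathbb B^n$ be a set of candidate error vectors. Consider the penalized least squares objective
$$J_A(x)=\|Ax-e\|+\sqrt d\,f(x),\qquad f:X\to[-1,1].$$
Suppose that a subset $X'\subsetneq X$ satisfies
$$\mathbb E\inf_{X\setminus X'}J_G-\mathbb E\inf_XJ_G>2(\varepsilon\sqrt d+u).$$
Under the hypotheses of Theorem 1, two applications of (3) show that every minimizer of $J_\Phi$ lies in $X'$, with probability at least $1-6e^{-u^2/2}$. Exact Gaussian error formulas are proved through gaps of this kind [5]. Whenever the gap has order $\sqrt d$, the conclusion transfers, even if $X$ and $f$ are nonconvex.

Problems of higher order describe uniform guarantees. For $\lambda,\sigma\in[0,1]$, consider
$$\sup_{x,z\in X}\;\sup_{\|e\|\le\sigma\sqrt d}\;\inf_{z'\in X}\Big[\lambda\sqrt d\,\|z-x\|-\|A(z-x)-e\|+\|A(z'-x)-e\|\Big].$$
This is the worst error of a least squares estimate $z$ under adversarial noise, with a charge for its suboptimality. After division by 4 it is a problem of order 4, so it too has its Gaussian value.

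## V. Conclusions

A cascade of eight fast transforms reproduces the Gaussian value of every Lipschitz problem of bounded order, to leading order in the intrinsic dimension. The sharp Gaussian theory of low dimensional models is therefore available at a cost of $O(n\log n)$ per matrix-vector product.

The constant $K(k,\varepsilon)$ produced by the proof is at least exponential in $\varepsilon^{-2}$, so the theorem gives no useful numerical bounds at moderate sizes. It also leaves the cost of subspace selection in GCoSaMP unchanged. Reducing the number of transforms, and comparing the cascade with a Haar rotation when $d$ is proportional to $N$, are natural next problems.

## Appendix A. Proof of Lemma 2

We describe the large transform coefficients of a sparse vector by the steps of a descent method. Covering by mistake bounds is due to Zhang [26]. Multiscale approximation and descent arguments for restricted isometries appear in [9], [10].

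Put $\eta=s/N$. We may assume that $\eta$ is below a small absolute constant. For $s$-sparse unit vectors $x,y$, let $b=Fx$ and $a=F^Ty$. Then
$$\langle y,Vx\rangle=\langle a,R_*b\rangle=\sum_i\epsilon_ia_ib_{\pi(i)}.$$

*Step 1: short descriptions.* The rows $\phi_i$ of $F$ satisfy $\|\phi_i\|_5\le\sigma:=2N^{-0.3}$, and $\|x\|_{5/4}\le s^{0.3}$. The function $\Psi(\theta)=\frac12\|\theta\|_5^2$ satisfies the standard smoothness inequality
$$\Psi(\theta+v)\le\Psi(\theta)+\langle\nabla\Psi(\theta),v\rangle+2\|v\|_5^2.$$

Start from $\theta=0$ and run stages $j=0,1,\dots$, with $\tau_j=2^{-j}$. During stage $j$, as long as some $i$ has $|\langle\phi_i,x-\nabla\Psi(\theta)\rangle|>\tau_j/4$, add $\pm\tau_j\phi_i/(16\sigma^2)$ to $\theta$, with the sign of that inner product.

Each step lowers $\Psi(\theta)-\langle x,\theta\rangle$ by at least $\tau_j^2/(128\sigma^2)$. This quantity starts at zero and is at least $-\frac12\|x\|_{5/4}^2$. The numbers $M_j$ of steps in the stages therefore satisfy
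$$\sum_jM_j\tau_j^2\le256\,\eta^{0.6}.\tag{7}$$

At the end of stage $j$, put $S_j=\{i:|\langle\phi_i,\nabla\Psi(\theta)\rangle|>\tau_j/2\}$. Then
$$\{i:|b_i|\ge\tau_j\}\subset S_j\subset\{i:|b_i|>\tau_j/4\}.$$
In particular, $|S_j|\le16\cdot4^j$. Since $\|b\|_\infty\le2\sqrt\eta$, the set $S_j$ is empty unless $\tau_j<8\sqrt\eta$.

A *history* up to stage $j$ lists, for each stage up to $j$, the multiset of signed indices used. It determines $S_j$. The same construction with $F^T$ and $y$ gives $M_j'$ and $S_j'$.

*Step 2: overlaps.* Put $\rho_j=4^j/N$, and consider only stages with $\rho_j\le1/4$. Give a history up to stage $j$ the weight $\prod_{i\le j}\rho_i^{4M_i}$. There are $2N$ signed indices, so the total weight of all histories is
$$\prod_{i\le j}(1-\rho_i^4)^{-2N}\le\exp(3N\rho_j^4).$$

Fix stages $j,l$, and set $r=\max\{j,l\}$ and $\lambda=0.1\log(1/\rho_r)$. Let $O_{jl}=|S_j'\cap\pi^{-1}S_l|$. Form the weighted sum of $e^{\lambda O_{jl}}$ over all pairs of histories whose sets obey the size bounds above. By (F3), its expectation is at most
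$$\exp\big(6N\rho_r^4+256\cdot4^{j+l}\rho_r^{-0.1}/N\big).$$
With probability at least $1-N^{-3}$, every term is at most $N^3$ times this bound.

Take logarithms and divide by $\lambda$. Use $\log(1/\rho_i)\le(1+r-i)\log(1/\rho_r)$, whose case $i=0$ also bounds $\log N$. We obtain
$$O_{jl}\le C\Big[\frac{4^{j+l}}N\rho_r^{-0.1}+\sum_{i\le r}(1+r-i)(M_i+M_i')+N\rho_r^4+1+r\Big].\tag{8}$$
There are at most $N$ pairs $(j,l)$. With probability at least $1-N^{-2}$, inequality (8) thus holds for all of them, and for all $s,x,y$.

*Step 3: small entries.* Let $J$ be the largest index with $\rho_J\le\eta^{1/3}$, so that $\tau_J\le2\eta^{-1/6}/\sqrt N$. Clip $a$ and $b$ at level $\tau_J$, and write
$$\langle a,R_*b\rangle=\langle\bar a,R_*b\rangle+\langle\tilde a,R_*\bar b\rangle+\langle\tilde a,R_*\tilde b\rangle.$$
Given $\pi$, the first two terms form a Rademacher sum whose coefficient vector has norm at most $2\tau_J$. They are $C$-Lipschitz in $(x,y)$.

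The $s$-sparse unit vectors have an $\eta$-net of size $e^{C\ell(s)}$. By (F1) and $\ell(s)\ge\log N$, with probability at least $1-N^{-3}$ these two terms are uniformly bounded by
$$C\tau_J\sqrt{\ell(s)}+C\eta\le C\eta^{0.3}.$$

*Step 4: large entries.* Only indices with $|a_i|,|b_{\pi(i)}|>\tau_J$ contribute to the third term. Those for which $|a_i|/|b_{\pi(i)}|$ lies outside $[\eta^{0.3},\eta^{-0.3}]$ contribute at most
$$\eta^{0.3}\sum_i(a_i^2+b_i^2)=2\eta^{0.3}.$$
The others contribute at most $4\sum\tau_j\tau_lO_{jl}$. The sum is over $j,l\le J$ with $2^{|j-l|}\le2\eta^{-0.3}$ and $\tau_r<8\sqrt\eta$.

Insert (8). Its first term contributes at most $C\sum_{r\le J}\rho_r^{0.9}\le C\eta^{0.3}$. For fixed $r$, the admissible products $\tau_j\tau_l$ sum to at most $C\eta^{-0.3}\tau_r^2$. By (7), the remaining terms contribute at most
$$C\eta^{-0.3}\Big[\sum_i(M_i+M_i')\tau_i^2+\sum_{r\le J}\rho_r^3+\sum_{\tau_r<8\sqrt\eta}(1+r)\tau_r^2\Big]\le C\eta^{0.3}.$$
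A union bound over $s$ gives total failure probability at most $2N^{-2}\le1/N$. ∎

## Appendix B. Proof of Lemma 3

The splitting into large and small entries follows a standard pattern; compare [11], [16].

(a) Put $t=\lceil\ell(s)\rceil\le N$, and let $z$ be an $s$-sparse unit vector. The $t$ largest entries of $V^Tz$ have norm at most $\kappa_V(t)$. The others have magnitude at most $\kappa_V(t)/\sqrt t$. Cauchy–Schwarz on the first part and (F1) on the second give
$$\|\langle V^Tz,Rx\rangle\|_{L_t}\le2\kappa_V(t).$$
Take the maximum over $1/2$-nets of all coordinate spheres of dimension $s$. Together these have at most $e^{3t}$ points. Hence the $L_t$ norm of $\|VRx\|_{(s)}$ is at most $4e^3\kappa_V(t)\le C(s/N)^{0.28}$. Since $t\ge s$, the claim follows.

(b) Put $\alpha=\|a\|_{(t)}$ and $\beta=\|b\|_{(t)}$. Let $I$ and $I'$ index the $t$ largest entries of $a$ and $b$. At most $2t$ indices $i$ have $i\in I$ or $\pi(i)\in I'$, and they contribute at most $2\alpha\beta$.

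Given $\pi$, the remaining sum has $L_t$ norm at most $\sqrt{tY}$, where
$$Y=\sum_ic_{i\pi(i)},\qquad c_{ij}=a_i^2b_j^2\,1_{\{i\notin I,\,j\notin I'\}}\le\alpha^2\beta^2/t^2.$$
Conditionally on any fewer than $t$ prescribed values of $\pi$, the mean of $Y$ is at most
$$q=\alpha^2\beta^2/t+2\|a\|^2\|b\|^2/N.$$
Expanding $Y^t$ one factor at a time gives $\mathbb EY^t\le q^t$. The remaining sum therefore has $L_t$ norm at most $\sqrt{tq}$, which proves (b).

(c) Write $\langle y,Ux\rangle=\langle a,Rb\rangle$, with the independent vectors $a=V^TR'^Ty$ and $b=VR''x$. For integers $t\le N/2$, parts (a) and (b) give the bound $C(t/N)^{0.56}+\sqrt{2t/N}$. Other values of $t$ follow by rounding up or from $|\langle y,Ux\rangle|\le1$. ∎

## Appendix C. Proof of Lemma 4

We use Lindeberg replacement with smoothed maxima, as in [27], [18]. Here only the $N$ signs of the middle permutation are replaced. The permutation itself supplies the Gaussian covariance.

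### Bilinear objectives

We first prove (4) when the objective is $\langle y_\omega,Ax_\omega\rangle+\psi_\omega$, where $x_\omega,y_\omega\in\mathbb B^N$, $\psi_\omega\in\mathbb R$ and $A=\sqrt N\,U$.

Put $\eta=h/N$. We will choose a clipping parameter $B$ large in terms of $k,\delta$, and then require $\eta$ to be small in terms of $k,\delta,B$. Set
$$a_\omega=V^TR'^Ty_\omega,\qquad b_\omega=VR''x_\omega,$$
and clip these vectors at level $B/\sqrt N$.

*Step 1: clipping.* Apply Lemma 3(a) with $s=h$ and with $s=\lceil N/B^2\rceil\ge h$. At most $N/B^2$ entries are clipped. By (F1), outside an event of probability $e^{-h}/3$, all $\omega$ satisfy
$$\|a_\omega\|_{(h)},\|b_\omega\|_{(h)}\le C\eta^{0.28},\qquad\|\tilde a_\omega\|,\|\tilde b_\omega\|\le CB^{-1/2}.\tag{9}$$
Fix such $R',R''$, and define
$$Z_\omega=\sqrt N\langle\bar a_\omega,R\bar b_\omega\rangle=\sum_i\epsilon_ic_{i\omega},\qquad|c_{i\omega}|\le B^2/\sqrt N.$$
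We have $\langle a,Rb\rangle-\langle\bar a,R\bar b\rangle=\langle\tilde a,Rb\rangle+\langle\bar a,R\tilde b\rangle$. Lemma 3(b) with $t=h$ shows that, outside another event of probability $e^{-h}/3$,
$$\max_\omega|\langle y_\omega,Ax_\omega\rangle-Z_\omega|\le C(\eta^{0.06}+B^{-1/2})\sqrt h.\tag{10}$$

*Step 2: covariance.* Given $\pi$, the covariance of $Z$ is $\Gamma_{\omega\omega'}=\sum_ic_{i\omega}c_{i\omega'}$. Its mean over $\pi$ is $\langle\bar a_\omega,\bar a_{\omega'}\rangle\langle\bar b_\omega,\bar b_{\omega'}\rangle$. By (9) and orthogonality, this is within $CB^{-1/2}$ of
$$\Gamma^G_{\omega\omega'}=\langle y_\omega,y_{\omega'}\rangle\langle x_\omega,x_{\omega'}\rangle,$$
the covariance of $Z^G_\omega=\langle y_\omega,Gx_\omega\rangle$.

A transposition changes $\Gamma_{\omega\omega'}$ by at most $4B^4/N$. By (F3), outside a third event of probability $e^{-h}/3$,
$$\max_{\omega,\omega'}|\Gamma_{\omega\omega'}-\Gamma^G_{\omega\omega'}|\le\Delta:=C(B^{-1/2}+B^4\sqrt\eta).\tag{11}$$
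Fix such a $\pi$.

*Step 3: smoothing.* Let $\beta=4\sqrt h/\delta$. For $z\in\mathbb R^\Omega$, let $Q(z)$ be the iterated optimum of $z_\omega+\psi_\omega$. Define $S(z)$ by replacing each maximum with $\beta^{-1}\log\sum e^{\beta(\cdot)}$, and each minimum with $-\beta^{-1}\log\sum e^{-\beta(\cdot)}$. Then $|S-Q|\le h/\beta$.

For one smoothed optimum, the absolute values of the partial derivatives of orders 1, 2 and 3 sum to at most $1$, $2\beta$ and $6\beta^2$. By the chain rule, the corresponding bounds for $S$ are $1$, $C_k\beta$ and $C_k\beta^2$. For $|\lambda|\le\beta$, the function $\varphi=e^{\lambda S}$ therefore satisfies
$$\sum|\partial^2\varphi|\le C_k\beta^2\varphi,\qquad\sum|\partial^3\varphi|\le C_k\beta^3\varphi,\qquad\varphi(z+v)\le e^{\beta\|v\|_\infty}\varphi(z),\tag{12}$$
where each sum runs over all partial derivatives of the indicated order.

*Step 4: replacement.* Put $\theta=\beta B^2/\sqrt N$, which is at most 1 for small $\eta$. Let $c_i=(c_{i\omega})_\omega$, and let $g$ be standard normal. The first two moments of $\epsilon_i$ and $g$ agree. Taylor's formula and (12) give
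$$|\mathbb E\varphi(z+\epsilon_ic_i)-\mathbb E\varphi(z+gc_i)|\le C_k\theta^3\varphi(z)\le C_k\theta^3\,\mathbb E\varphi(z+gc_i).$$
Replacing all signs by independent Gaussians thus shows that $\mathbb E\varphi(Z)\le e^{C_kN\theta^3}\mathbb E\varphi(Z')$, where $Z'$ is centered Gaussian with covariance $\Gamma$.

Take $Z'$ independent of $Z^G$, and set $Z^\tau=\sqrt\tau Z'+\sqrt{1-\tau}Z^G$. Gaussian integration by parts, together with (11) and (12), gives
$$\frac{d}{d\tau}\mathbb E\varphi(Z^\tau)=\frac12\sum_{\omega,\omega'}(\Gamma-\Gamma^G)_{\omega\omega'}\,\mathbb E\,\partial_\omega\partial_{\omega'}\varphi(Z^\tau)\le C_k\Delta\beta^2\,\mathbb E\varphi(Z^\tau).$$
Consequently,
$$\mathbb E\varphi(Z)\le e^\Lambda\,\mathbb E\varphi(Z^G),\qquad\Lambda=C_kh\big(\delta^{-3}B^6\sqrt\eta+\delta^{-2}\Delta\big).$$

Choose $B$, and then the bound on $\eta$, so that $\sqrt{2\Lambda}$ and the right side of (10) are each at most $\delta\sqrt h/4$. Since $Q(Z^G)=\nu(G)$ is 1-Lipschitz in $G$, (F2) yields
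$$\mathbb Ee^{\lambda(Q(Z)-\mathbb E\nu(G))}\le\exp\big(\Lambda+2|\lambda|h/\beta+\lambda^2/2\big).$$
Take $\lambda=\pm(u+\sqrt{2\Lambda})$, which satisfies $|\lambda|\le\beta$. Markov's inequality gives
$$\mathbb P\big(|Q(Z)-\mathbb E\nu(G)|>\tfrac34\delta\sqrt h+u\big)\le2e^{-u^2/2}.$$
Adding (10) and the three exceptional events proves (4) for bilinear objectives.

### Lipschitz objectives

Let $\gamma$ be small in terms of $k,\delta$, and put $\varrho=\sqrt h/\gamma$. Choose a $\gamma\sqrt h$-net $\mathcal Z$ of $\varrho\mathbb B^m$ and a $\gamma^2$-net $\mathcal Y$ of $\mathbb S^{m-1}$, each with at most $(3/\gamma^2)^m$ points. Define
$$\tilde L_\omega(v)=\min_{z\in\mathcal Z^k}\;\max_{j\le k,\;y\in\mathcal Y}\big[L_\omega(z)+\langle y,v_j-z_j\rangle\big].$$

If all $\|v_j\|\le\varrho$, then $|\tilde L_\omega(v)-L_\omega(v)|\le2\gamma\sqrt h$. For the upper bound, take $z$ nearest to $v$. For the lower bound, use $\max_{y\in\mathcal Y}\langle y,q\rangle\ge(1-\gamma^2)\|q\|$ and the Lipschitz property. Both functions are 1-Lipschitz. The resulting values therefore satisfy, for every $A$,
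$$|\tilde\nu(A)-\nu(A)|\le2\gamma\sqrt h+2(M(A)-\varrho)_+,\qquad M(A)=\max_{\omega,j}\|Ax_{\omega j}\|.$$

Lemma 3(c), a $1/2$-net of $\mathbb S^{m-1}$ and $m\le h$ give $\|M(A)\|_{L_{2h}}\le C_k\sqrt h$. The same bound holds for $G$. Hence
$$\mathbb P(M(A)>\varrho)\le e^{-h}/2,\qquad\mathbb E(M(G)-\varrho)_+\le\mathbb EM(G)^2/\varrho\le C_k\gamma\sqrt h.$$

The problem $\tilde\nu$ has a bilinear objective and $k+2$ successive optimizations. It has at most $e^{h'}$ choices, where $h'=\lceil C(k,\gamma)h\rceil\ge h+1$. Apply the bilinear case with an accuracy $\delta'$ satisfying $\delta'\sqrt{h'}\le\delta\sqrt h/2$. For small $\gamma$, this proves (4). ∎

## Appendix D. Proof of Lemma 5

Put $T=Z-p$ and $w=w(T)=w(Z)$, and regard $T$ as a subset of $\mathbb R^N$. Extend $A$ to a matrix $A'$ with $m+1$ rows. For $\Phi$, use the next row of $\sqrt N\,U_1U_2$; for $G$, use an independent Gaussian row.

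We first show that for each fixed unit $y\in\mathbb R^{m+1}$,
$$\Big|\sup_{x\in T}\langle y,A'x\rangle-w\Big|\le C\delta\sqrt d\quad\text{with probability at least }1-Ce^{-3h}.\tag{13}$$
For $G$ this follows from (F2). For $\Phi$ we use a coupling.

*Step 1: a Gaussian profile.* Pad $y$ with zeros and set $a=\sqrt N\,U_1^Ty$. Define
$$D(v,v')=\min_P\|v-Pv'\|,$$
where $P$ ranges over signed permutations. This is a pseudometric, and it is 1-Lipschitz in each argument.

The empirical law of a Gaussian sample converges in mean, in the Wasserstein-2 distance, to the normal law. Hence independent standard Gaussian vectors $g,g'\in\mathbb R^q$ satisfy $\mathbb ED(g,g')=o(\sqrt q)$. For $q$ large in terms of $\delta$, we can thus fix $\zeta_q\in\mathbb R^q$ with $\mathbb ED(g,\zeta_q)\le\delta\sqrt q$.

Let $M=\lfloor c(1,\delta)N/2\rfloor$, which is large when $c'(\delta)$ is small. Divide the coordinates into groups $I$ of sizes $q\in[M,2M]$. For each group, apply Lemma 4 to the rows $I$ of $\sqrt N\,U_1^T$. Use the single vector $y$ and the objective $D(\cdot,\zeta_q)$, take both size parameters of that lemma equal to $q$, and take $u=\delta\sqrt q$. This gives
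$$D(a_I,\zeta_q)\le3\delta\sqrt q$$
outside an event of probability $3e^{-\delta^2M/2}$.

Let $g'\sim\mathcal N(0,I_N)$ be independent of everything else. By (F2), $D(g'_I,\zeta_q)\le2\delta\sqrt q$ outside an event of probability $e^{-\delta^2M/2}$. Summing squares over the groups, we obtain
$$D(a,g')\le5\delta\sqrt N\tag{14}$$
outside an event of probability $4(N/M)e^{-\delta^2M/2}$. This is at most $e^{-3h}$ when $c'(\delta)$ is small enough.

*Step 2: coupling.* The law of $U_2^T$ is invariant under right multiplication by signed permutations. Thus $\sqrt N\,U_2^TU_1^Ty$ has the law of $U_2^TRa$, where $R$ is a new independent random signed permutation.

Let $P$ attain $D(a,g')$, and write
$$Ra=g+\xi,\qquad g=RPg'.$$
The matrix $RP$ is uniform and independent of $g'$, so $g$ is standard Gaussian. The pair $(g,\xi)$ is independent of $U_2$, and $\|\xi\|\le5\delta\sqrt N$ on the event (14).

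The vector $U_2^Tg$ is standard Gaussian. By (F2), $\sup_T\langle U_2^Tg,x\rangle$ is within $C\sqrt h\operatorname{diam}Z\le C\delta\sqrt d$ of $w$, outside an event of probability $2e^{-3h}$.

Given $\xi$ with $\|\xi\|\le5\delta\sqrt N$, Lemma 3(c) gives $\|\langle U_2^T\xi,x\rangle\|_{L_t}\le C\delta\sqrt t\,\|x\|$. By (F4),
$$\sup_T|\langle U_2^T\xi,x\rangle|\le C\delta\big(w+\sqrt h\operatorname{diam}Z\big)\le C\delta\sqrt d$$
outside an event of probability $e^{-3h}$. This proves (13).

*Step 3: the ball.* We use the net argument from Milman's proof of Dvoretzky's theorem. A $\delta$-net of $\mathbb S^m$ can be chosen with at most $e^h$ points. Thus (13) holds on the whole net with probability at least $1-Ce^{-2h}$.

On this event, $W=\sup_T\|A'x\|$ satisfies $W\le w+C\delta\sqrt d+\delta W$. It follows, for some $\theta=C\delta\sqrt d$, that $W\le w+\theta$ and that every unit $y$ admits $x\in T$ with $\langle y,A'x\rangle\ge w-\theta$. For this $x$,
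$$\|A'x-wy\|^2\le(w+\theta)^2-2w(w-\theta)+w^2=4w\theta+\theta^2\le C\delta d.$$

Deleting the last coordinate maps $w\mathbb S^m$ onto $w\mathbb B^m$. Every point of $w\mathbb B^m$ is therefore within $C\sqrt{\delta d}$ of $AT$. Also $AT\subset(w+\theta)\mathbb B^m$. Translating by $Ap$ completes the proof. ∎
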